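# The telescope conjecture fails for noetherian commutative ring spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a 2-periodic rational $\mathbb E_\infty$-ring with local artinian homotopy ring for which the telescope conjecture fails. It has a nonzero module with zero tensor square, and at least $2^{2^{\aleph_0}}$ Bousfield classes. Thus noetherian commutative ring spectra need not be stratified, and Mathew's residue fields need not detect nonzero modules. The same failures occur for the rational cochains on a simply connected space with finitely generated cohomology ring.

## 1. Introduction

Call an $\mathbb E_\infty$-ring $A$ *noetherian* if $\pi_*A$ is noetherian. There are two standard ways in which $\pi_*A$ might control the category $\mathrm{Mod}(A)$ of all modules.

- *Stratification:* localizing subcategories correspond, by support, to sets of homogeneous primes of $\pi_*A$.
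- *The telescope conjecture:* every smashing (colimit-preserving) localization is finite, meaning that its kernel is generated by compact objects.

The first implies the second [BIK, Theorem 6.3].

**Previous results.** Neeman [Ne1] proved both statements for discrete noetherian rings. Stratification is also known for noetherian rings of the following kinds:

- formal commutative dg algebras [BIK];
- ring spectra with weakly regular homotopy ring [DS];
- bounded connective commutative dg rings [SW];
- cochains on many spaces [Sh, BCHV].

Mathew [Ma] removed all regularity assumptions for *compact* modules in characteristic zero. For a noetherian rational $\mathbb E_\infty$-ring he constructed residue fields, proved that they detect nilpotence, and classified the thick subcategories of perfect modules. Barthel–Hyslop–Ramzi [BHR] and Hyslop [Hy] extended this theory to arbitrary rational $\mathbb E_\infty$-rings.

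For arbitrary modules the problem has been posed several times. Hovey, Palmieri and Strickland conjectured that in a noetherian stable homotopy category the Bousfield class attached to each prime is minimal [HPS, §6.1]. Mathew asked whether his residue fields detect all nonzero modules [Ma, last remark of §4]. Dell'Ambrogio and Stanley [DS] asked whether the noetherian hypothesis alone suffices for their results, which include stratification and the telescope conjecture.

To my knowledge, all previous counterexamples among commutative ring spectra have non-noetherian homotopy [Ke, Ne2, DP, BHLS, BH]. For stable categories without reference to a tensor product, Frolov [Fr] has a smooth proper counterexample to the telescope conjecture.

**New results.** We disprove the minimality conjecture and answer both questions negatively.

**Theorem A.** *Let $k$ be a field of characteristic zero and $\kappa=k[u^{\pm1}]$, with $|u|=2$. There is an augmented $\mathbb E_\infty$-$\kappa$-algebra $A$ such that $\pi_0A\oplus\pi_1A$ is finite-dimensional over $k$, the kernel of $\pi_*A\to\kappa$ is nilpotent, and the following hold.*

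*(a) $\mathrm{Mod}(A)$ has a smashing localization that is not finite.*

*(b) There is a module $X\neq0$ with $X\otimes_AX=0$. In particular $X\otimes_A\kappa=0$.*

*(c) $\mathrm{Mod}(A)$ has at least $2^{2^{\aleph_0}}$ Bousfield classes.*

Here $\pi_*A$ has a single homogeneous prime, and $\kappa$ is its residue field. If only (b) and (c) are required, one can take $\dim_k(\pi_0A\oplus\pi_1A)=70$.

**Corollary B.** *There is a simply connected space $Y$, with $H^*(Y;\mathbb Q)$ finite free over a polynomial ring $\mathbb Q[u]$, such that $C^*(Y;\mathbb Q)$ has a non-finite smashing localization, a nonzero module with zero tensor square, and at least $2^{2^{\aleph_0}}$ Bousfield classes. There is also a connective $\mathbb E_\infty$-ring with these three properties, with $\pi_0=\mathbb Q$ and $\pi_*$ finite free over $\mathbb Q[u]$.*

**Method.** In §§3–5 we glue an infinite chain of dg Lie algebras so that almost all homology cancels, while an infinite-dimensional abelian Lie algebra stays visible in nilpotent quotients. This is in the spirit of embeddings into acyclic groups [BDH]. It gives an algebra $B$ with finite-dimensional cohomology that maps to an infinite exterior algebra. Parts (b) and (c) then follow by colimit arguments modelled on [Ne2, DP].

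In §§6–7 we take an equivariant version of the idempotent ideal $(t^{1/2^\infty})$ and factor its multiplication through a $B$-module with finite-dimensional cohomology. Section 8 deduces (a). The link between idempotent ideals and smashing localizations goes back to Wodzicki, Keller [Ke] and Krause [Kr].

## 2. Preliminaries

Until §9, everything is $\mathbb Z/2$-graded over $k$. A $\mathbb Z/2$-graded commutative dg algebra (cdga) is the same as a $\mathbb Z$-graded cdga over $\kappa$. It therefore defines an $\mathbb E_\infty$-$\kappa$-algebra with the same derived category of modules, and $k$ corresponds to $\kappa$. Tensor products in $\mathrm{Mod}(R)$ are derived. We write $V^{n|n}=V^n\oplus V[1]^n$.

Let $\mathfrak a_j$ be the abelian Lie algebra on even elements $x_1,\dots,x_j$, and let $\Lambda_j=\Lambda(\xi_1,\dots,\xi_j)$ be its cochain algebra. Put $\mathfrak a=\bigcup\mathfrak a_j$ and $\Lambda=\bigcup\Lambda_j$. We also regard $\mathfrak a_j$ and $\Lambda_j$ as quotients of $\mathfrak a$ and $\Lambda$.

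### Killing modules

A map of $R$-modules $f:Q\to R$ *kills* a module $M$ if $f\otimes M:Q\otimes M\to M$ is null. If $R$ is augmented, $M$ *has $m$ layers* if it is an iterated extension of $m$ modules restricted from $k$.

**Lemma 2.1.** *If $f$ kills $M'$ and $g$ kills $M''$, then $f\otimes g$ kills the middle term of any cofibre sequence $M'\to M\to M''$. If $I$ is the fibre of $R\to k$ and $M$ has $m$ layers, then $I^{\otimes m}\to R$ kills $M$.*

*Proof.* The map $g\otimes M$ lifts to $M'$, which $f$ kills. If $M$ is restricted from $k$, then $M\to k\otimes_RM$ is split injective, so $I\to R$ kills $M$. Now induct on $m$. ∎

### Lie algebra homology

For a dg Lie algebra $\mathfrak l$ and a dg module $M$, let $C_*(\mathfrak l;M)$ be the Chevalley–Eilenberg complex. The full linear dual $C^*(\mathfrak l)=C_*(\mathfrak l;k)^\vee$ is an augmented cdga, and $C_*(\mathfrak l;M)^\vee$ is a module over it.

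The Lie algebras and modules whose homology we compute all lift to nonnegatively $\mathbb Z$-graded ones. The maps between them need only preserve parity.

Let $x$ be an even element. For a dg $k[x]$-module $M$, write $H_*(x;M)$ for the homology of the cone of $x:M\to M$. Suppose $x$ acts on a dg Lie algebra $\mathfrak n$ that is free as a graded Lie algebra. Suppose $M$ is a dg module over $kx\ltimes\mathfrak n$ that is free as a graded $U\mathfrak n$-module. Then there are natural isomorphisms
$$H_*(kx\ltimes\mathfrak n)=H_*(x;k\oplus\mathfrak n^{ab}[1]),\qquad H_*(kx\ltimes\mathfrak n;M)=H_*(x;M/\mathfrak nM).\tag{2.1}$$
Indeed, $C_*(\mathfrak n)\to k\oplus\mathfrak n^{ab}[1]$ and $C_*(\mathfrak n;M)\to M/\mathfrak nM$ are $x$-equivariant maps of first-quadrant double complexes. By freeness they are quasi-isomorphisms already for the Chevalley–Eilenberg differential alone. Taking cones of $x$ gives (2.1).

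### Good submodules

Let
$$\Delta=k[x]\beta\oplus k[x]w,\qquad d\beta=0,\quad dw=x\beta,$$
with $\beta$ even. Then $\Delta\simeq k$, and $H_*(x;\Delta)$ has a basis $[\beta],[w]$, where $[w]$ is represented by $w\pm x\wedge\beta$.

Let $\pi:M\to W$ be a map of dg $k[x]$-modules, where $W$ has zero differential. In applications $\pi$ is $\mathfrak n\to\mathfrak n^{ab}$ or $M\to M/\mathfrak nM$. Call a finite-dimensional graded $k[x]$-submodule $J\subset M$ *good* if:

- $\pi$ maps $J$ isomorphically onto a direct summand of $W$;
- $x$ is nilpotent on $J$, with all Jordan blocks of length at least two;
- $d|_J=xQ$ for a $k[x]$-linear map $Q$ from $J$ to the cycles in $\ker\pi$.

**Lemma 2.2.** *If $J$ is good and has $n$ Jordan blocks, there is a map $\Delta^{n|n}\to M$ such that the induced map to $H_*(x;W)$ kills the classes $[\beta]$ and sends the classes $[w]$ to a basis of $H_*(x;\pi J)$.*

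*Proof.* For a block with generator $m$ and socle spanned by $m_0$, use the two assignments
$$(\beta,w)\mapsto(Qm,m),\qquad(\beta,w)\mapsto(m_0,0).$$
They have opposite parities. They define chain maps because $dm=xQm$ and $dm_0=Q(xm_0)=0$. In $H_*(x;W)=W/xW\oplus(\ker x)[1]$ both classes $[\beta]$ vanish. The classes $[w]$ map to $\pi m$ in the first summand and $\pm\pi m_0$ in the second. ∎

## 3. Many relations from four Jordan blocks

Fix integers $a,b\ge1$. We construct an element $c$ commuting with $x$, such that $a$ relations of the form $c\beta=0$ can be imposed using only four Jordan blocks. Symbols with index below the stated range are zero, and sums run over indices in range.

Let $\mathfrak f$ be the free graded Lie algebra on even generators $p_i,q_i$ ($0\le i<a+b$) and odd generators $r_h,r'_h$ ($1\le h<a$). Let $x$ act as the derivation
$$xp_i=p_{i-1},\quad xq_i=q_{i-1},\quad xr_h=r'_h,\quad xr'_h=0.$$
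For $0\le h<a$ put
$$z_h=\sum_{i+j=h}(-1)^i[p_i,q_j],\qquad \tilde z_h=\sum_{i+j=h+1}(-1)^ij\,[p_i,q_j].$$
Comparing coefficients gives $x\tilde z_h=z_h$ and $xz_h=0$. Define $dr_h=z_h$, and let $d$ vanish on the other generators. Then $d$ commutes with $x$.

The span of the generators is good and has $a+1$ blocks: take $Qr_h=\tilde z_h$, $Qr'_h=z_h$, and $Qp_i=Qq_i=0$. Set
$$\mathfrak b=kx\ltimes\mathfrak f,\qquad c=[p_0,z_0].$$
The element $c$ is an even cycle commuting with $x$.

Define a dg $\mathfrak b$-module $M$, free over $U\mathfrak f$, as follows. It has generators $\beta_0,\dots,\beta_{a-1}$, all of one parity, killed by $x$ and $d$. Let $\gamma$ denote either of the sequences $\beta=(\beta_\tau)$ and $p_0\beta=(p_0\beta_\tau)$. For each of these two choices there are further generators $m_l(\gamma),m'_l(\gamma)$ of the opposite parity, for $-b\le l<a$. The operator $x$ lowers $l$ by one, and
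$$dm_l(\gamma)=\sum_{j+\tau=l}q_j\gamma_\tau,\qquad dm'_l(\gamma)=\sum_{i+\tau=l}(-1)^\tau p_i\gamma_\tau.\tag{3.1}$$

Let $J$ be the span of the $m_l(\gamma)$ and $m'_l(\gamma)$. It consists of four blocks of length $a+b$. Replacing $l$ by $l+b$ on the right sides of (3.1) defines a $k[x]$-linear map $Q_0$ from $J$ to the cycles in $\mathfrak fM$, and
$$d|_J=Q_0x^b.\tag{3.2}$$
In particular $J$ is good.

**Lemma 3.1.** *For $0\le\sigma<a$ there is $w_\sigma\in\mathfrak fM$ with $xw_\sigma=0$ and $dw_\sigma=c\beta_\sigma$.*

*Proof.* Put
$$e_\sigma(\gamma)=\sum_{i+l=\sigma}(-1)^ip_im_l(\gamma)-\sum_{j+l=\sigma}(-1)^lq_jm'_l(\gamma).$$
Applying $x$ to either sum gives zero by telescoping. By (3.1),
$$de_\sigma(\gamma)=\sum_{i+j+\tau=\sigma}(-1)^i(p_iq_j-q_jp_i)\gamma_\tau=\sum_{h+\tau=\sigma}z_h\gamma_\tau.$$
For $h\ge1$, the element $[p_0,r_h]-[p_1,r'_h]$ is killed by $x$ and has differential $[p_0,z_h]$. So we may take
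$$w_\sigma=p_0e_\sigma(\beta)-e_\sigma(p_0\beta)-\sum_{h=1}^\sigma\big([p_0,r_h]-[p_1,r'_h]\big)\beta_{\sigma-h}.\qquad∎$$

## 4. The algebra $B$

Fix positive integers $a_j,b_j,n_j$ for $j\ge1$ such that
$$a_j\mid n_{j+1},\qquad a_j+1+8n_{j+1}/a_j\le n_j.\tag{4.1}$$
One choice is $(a_j,b_j,n_j)=(17,1,34)$. Part (a) will need larger values.

Let $\mathfrak b_j=kx_j\ltimes\mathfrak f_j$ and $c_j$ be given by §3 with parameters $a_j,b_j$. Let $M_j$ be the sum of $n_{j+1}/a_j$ copies of $M$ with $\beta$ even and equally many with $\beta$ odd. Thus $M_j$ has $n_{j+1}$ generators $\beta$ of each parity. Each has a companion $w$ from Lemma 3.1.

Let $\mathfrak n_j$ be the free graded Lie algebra on the generators of $\mathfrak f_j$, the generators of $M_j$, and some additional even cycles forming Jordan blocks of length two. Define $d$ and $x_j$ by the formulas of §3, reading the module action as the adjoint action. By (4.1), we can choose the number of additional blocks so that the generators other than the $\beta$'s form exactly $n_j$ blocks. Their span is good. Put $\mathfrak y_j=kx_j\ltimes\mathfrak n_j$.

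Let $\mathfrak t_j=kx_j\ltimes\mathrm{Lie}(\Delta^{n_j|n_j})$. Equivalently, $\mathfrak t_j$ is free on $x_j$ and $2n_j$ pairs $(\beta,w)$ with $dw=[x_j,\beta]$. We have maps of dg Lie algebras
$$\mathfrak t_j\xrightarrow{\ \lambda\ }\mathfrak y_j\xleftarrow{\ \rho\ }kx_j\times\mathfrak t_{j+1}.$$
Both fix $x_j$. The map $\lambda$ is given by Lemma 2.2. The map $\rho$ sends $x_{j+1}$ to $c_j$, and sends the pairs $(\beta,w)$ to the corresponding pairs in $M_j\subset\mathfrak n_j$.

For a dg Lie algebra $\mathfrak h$, define the wreath-type product
$$\mathfrak h^\natural=(k\partial_s\oplus k[s]\partial_t)\ltimes\mathfrak h[s,t].$$

**Lemma 4.1.** *There is a map $\chi:\mathfrak y_j\to\mathfrak t_{j+1}^\natural$ such that $\chi\rho$ sends $x_j$ to $\partial_s$ and restricts on $\mathfrak t_{j+1}$ to the inclusion of constants. In particular $\rho$ is injective.*

*Proof.* Write $\bar\beta,\bar w$ for the generators of $\mathfrak t_{j+1}$, and use divided powers $s^{(i)}=s^i/i!$. Set
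$$x_j\mapsto\partial_s,\qquad p_i\mapsto s^{(i)}\partial_t,\qquad q_i\mapsto s^{(i)}t^{(2)}x_{j+1}.$$
In each copy of $M$, set
$$\beta_\tau\mapsto\bar\beta_\tau,\qquad m_l(\beta)\mapsto\sum_{i+\tau=l}s^{(i)}t^{(2)}\bar w_\tau.$$
Send all other generators to zero.

These assignments are $x_j$-equivariant. We have $\chi(z_0)=tx_{j+1}$, and $\chi(z_h)=0$ for $h\ge1$ by the binomial theorem. Also $\chi([p_i,\beta_\tau])=0$. With (3.1), this shows that $\chi$ commutes with $d$. The same binomial identity gives $\chi(e_\sigma(\beta))=t\bar w_\sigma$. Hence $\chi(c_j)=x_{j+1}$ and $\chi(w_\sigma)=\bar w_\sigma$. ∎

Put
$$Y_j=C^*(\mathfrak a_{j-1}\times\mathfrak y_j),\qquad T_j=C^*(\mathfrak a_{j-1}\times\mathfrak t_j).$$
Both contain $\Lambda_j$, via the projections onto $\mathfrak a_j$. We have maps $\lambda^*:Y_j\to T_j$ and $\rho^*:Y_j\to T_{j+1}$, and $\rho^*$ is surjective by Lemma 4.1.

Let $\prod'Y_j$ be the algebra of sequences $(y_j)$ that are eventually equal to a fixed element of $\Lambda$. Define the cdga $B$ by the exact sequence
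$$0\to B\to{\prod_{j\ge1}}'\,Y_j\xrightarrow{\ (\rho^*y_{j-1}-\lambda^*y_j)_j\ }\bigoplus_{j\ge2}T_j\to0.\tag{4.2}$$
The last map is surjective: start with $y_j=0$ for large $j$ and solve downwards.

Taking the eventual value defines a map of cdgas $\varphi:B\to\Lambda$. Embed $\mathfrak a_{j+1}$ in $\mathfrak a_{j-1}\times\mathfrak y_j$ by $x_{j+1}\mapsto c_j$. Descending induction on $j$ gives
$$y_j|_{\mathfrak a_{j+1}}=\varphi(y)|_{\mathfrak a_{j+1}}\qquad(y\in B).\tag{4.3}$$

**Proposition 4.2.** *The algebra $H(B)$ has dimension $2+2n_1$, and its augmentation ideal is nilpotent.*

*Proof.* Let $\mathsf B_j$ and $\mathsf W_j$ be the duals of the spans of the classes $[\beta]$ and $[w]$ in $H_*(\mathfrak t_j)$. By (2.1) and Lemma 2.2,
$$H(T_j)=\Lambda_j\oplus(\Lambda_{j-1}\otimes\mathsf B_j)\oplus(\Lambda_{j-1}\otimes\mathsf W_j),$$
$$H(Y_j)=\Lambda_j\oplus(\Lambda_j\otimes\mathsf B_{j+1})\oplus(\Lambda_{j-1}\otimes\mathsf W_j).$$
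Here $\lambda^*$ is the identity on the first and third summands and zero on the second.

The elements $c_j$ and $w_\sigma$ vanish in $\mathfrak n_j^{ab}$. So $\rho^*$ is the inclusion $\Lambda_j\subset\Lambda_{j+1}$ on the first summand, the identity on the second, and zero on the third.

The last map of (4.2) is therefore surjective on cohomology, with kernel $\Lambda_1\oplus\mathsf W_1$. In particular $H(B)$ embeds in $H(Y_1)$, which is a finite-dimensional connected $\mathbb Z$-graded algebra. ∎

## 5. Nilpotent quotients, and parts (b) and (c)

**Proposition 5.1.** *There are a tower of surjections $\cdots\to\mathfrak g_2\to\mathfrak g_1$ of ordinary finite-dimensional nilpotent Lie algebras, compatible embeddings $\mathfrak a_j\subset\mathfrak g_j$, and compatible cdga maps $C^*(\mathfrak g_j)\to B$, with the following properties.*

1. *The composite $C^*(\mathfrak g_j)\to B\to\Lambda$ is restriction to $\mathfrak a_j$, followed by $\Lambda_j\subset\Lambda$.*
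2. *As a $C^*(\mathfrak g_j)$-module, $B$ has $2j+6$ layers.*

*Proof.* First, if $\mathfrak h$ is a nilpotent Lie algebra, every finitely generated subalgebra of $\mathfrak h^\natural$ is nilpotent, and hence finite-dimensional. To see this, we may assume that each generator is either a vector field or an element of $\mathfrak h[s,t]$. Give $s$ weight one. Give $t$ a weight so large that all the given vector fields strictly lower weight. A nonzero iterated bracket has boundedly many entries from $\mathfrak h[s,t]$, since $\mathfrak h$ is nilpotent. By weight, it then has boundedly many vector-field entries.

A *family starting at $m$* is a collection of maps
$$\theta_i:\langle x_m,\dots,x_{i-1}\rangle\times\mathfrak y_i\to\mathfrak h\qquad(i\ge m)$$
with $\theta_i\rho=\theta_{i+1}\lambda$. A family starting at $m+1$ with target $\mathfrak h$ gives one starting at $m$ with target $\mathfrak h^\natural$. For $i>m$, compose $\theta_i$ with the inclusion of constants and send $x_m$ to $\partial_s$. For $i=m$, use $(\theta_{m+1}\lambda)^\natural\circ\chi$. Compatibility is Lemma 4.1. If $\mathfrak h$ is finite-dimensional, the new family lands in a finitely generated subalgebra, which we take as the new target.

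Begin at $m=j$ with the projections onto $kx_j$, and repeat this step down to $m=1$. We get a family with finite-dimensional nilpotent target $\mathfrak h_j$. For $i\ge j$, its member $\theta_i$ is the projection onto $\mathfrak a_j$ followed by a fixed injection. Put $\mathfrak g_j=\mathfrak h_1\times\dots\times\mathfrak h_j$. Pulling back cochains along the product family defines $C^*(\mathfrak g_j)\to B$, and (1) holds.

For (2), let $B_{\ge j}$ be defined like $B$, using only indices $\ge j$. There is an exact sequence of $C^*(\mathfrak g_j)$-modules
$$0\to B\to Y_1\times\dots\times Y_{j-1}\times B_{\ge j}\to T_2\times\dots\times T_j\to0.$$
It suffices to show that each factor in the last two terms has $j+3$ layers.

The action on $B_{\ge j}$ factors through $\Lambda_j$. Powers of the augmentation ideal of $\Lambda_j$ give it $j+1$ layers.

For the other factors, use the $\mathbb Z$-grading in which the $r_h,r_h'$ have degree one, the $\beta$'s have degree zero or one, and the generators $m_l,m'_l,w$ have degree one more than their $\beta$'s. All remaining generators have degree zero. Then $H_*(\mathfrak y_i)$ lies in degrees $\le4$ and $H_*(\mathfrak t_i)$ lies in degrees $\le3$.

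Each of these factors is thus connected, with cohomology in degrees $\le j+2$. Divide it by the acyclic ideal consisting of everything in degrees $>j+2$ and a complement to the cocycles in degree $j+2$. Filtering the quotient by degree gives $j+3$ layers. ∎

Let $G_j$ be the unipotent group with Lie algebra $\mathfrak g_j$, and let $\mathcal O_j$ be its coordinate ring. A Malcev basis through $\mathfrak a_j$ gives a subvariety $Z_j$ for which multiplication is an isomorphism
$$Z_j\times\exp(\mathfrak a_j)\cong G_j.\tag{5.1}$$
For a commutative $B$-algebra $A$ and a finite-dimensional representation $V$ of $G_j$, put
$$\underline V=A\otimes_{C^*(\mathfrak g_j)}C^*(\mathfrak g_j;V).$$
This construction is exact and symmetric monoidal in $V$. The module $\underline V$ is perfect, because $V$ is an iterated extension of trivial representations.

**Proposition 5.2.** *Statements (b) and (c) of Theorem A hold for every cdga $A$ with maps $B\to A\to B$ composing to the identity.*

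*Proof.* Regard $\Lambda$ as an $A$-algebra through $\varphi$. Let $G_j$ act on $\mathcal O_j$ by right translation. By (5.1) there is $s\in\mathcal O_j$ with $x_is=\delta_{ij}$ for $i\le j$. Choose a finite-dimensional subrepresentation $V$ containing $1$ and $s$.

The extension $k\to V\to V/k$ gives a map $\underline{V/k}[-1]\to A$. Let $g_j:A\to Q_j$ be its dual. These maps have two properties.

- Over $\Lambda$, the map $g_j$ can be followed by a map to $\Lambda[1]$ so that the composite is $\xi_j$. This map comes from the $\mathfrak a_j$-invariant vector $s\in V/k$.
- Over $\Lambda$, any tensor product of $n+1$ maps from $g_1,\dots,g_n$, with repetition allowed, is null. Indeed, their duals are defined over $\Lambda_n$ and vanish over $k$. They therefore lift to the augmentation ideal of $\Lambda_n$. Since $\Lambda_n$ has $n+1$ layers, Lemma 2.1 applies.

For a set $U$ of positive integers, put $U_n=U\cap[1,n]$ and
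$$X_U=\operatorname*{colim}_n\bigotimes_{j\in U_n}Q_j,$$
with transition maps given by the $g_j$.

If $U\cap U'=\emptyset$, then $X_U\otimes X_{U'}\otimes\Lambda\ne0$. Indeed, at every finite stage the unit maps to a nonzero product of distinct $\xi_j$.

If $|U_n|+|U'_n|-n$ is unbounded above, then $X_U\otimes X_{U'}\otimes\Lambda=0$. Indeed, the map from stage $m$ to stage $n$ involves at least $|U_n|+|U'_n|-2m$ factors $g_j$ with $j\le n$, so it is null for suitable $n$.

Hence $X=X_{\mathbb N}\otimes\Lambda$ is nonzero and $X\otimes X=0$. The Künneth formula gives $X\otimes k=0$. This proves (b).

For $\Sigma\subset\mathbb N$, let $U(\Sigma)$ be the set of integers in $\bigcup_{r\in\Sigma}(3^r,3^{r+1}]$. Choose a family $\mathcal F$ of $2^{\aleph_0}$ infinite subsets of $\mathbb N$ with pairwise finite intersections. For $\Sigma,\Sigma'\in\mathcal F$, the two criteria above give
$$X_{U(\Sigma)}\otimes X_{U(\mathbb N\setminus\Sigma')}\otimes\Lambda\neq0\iff\Sigma=\Sigma'.$$
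So the modules $\bigoplus_{\Sigma\in\mathcal F'}X_{U(\Sigma)}$, for $\mathcal F'\subset\mathcal F$, have pairwise distinct Bousfield classes. ∎

Taking $A=B$ with $n_1=34$ gives the 70-dimensional example.

## 6. An equivariant algebra with an idempotent ideal

From now on take
$$b_j=2\cdot4^j,\qquad a_j=2^{(j+4)^3},\qquad n_j=4a_j.$$
Then
$$8b_j^2\,n_{j+1}/a_j\le a_j,\qquad 2^{2j^2+4j}\le a_j.\tag{6.1}$$
With $i=j+4\ge5$, the first inequality reads $3i^2+7i-8\le i^3$. It implies (4.1).

Let $\alpha$ range over the dyadic rationals in $(0,1)$. Let $|\alpha|$ be the least $v$ with $2^v\alpha\in\mathbb Z$. For $v\ge1$ and $n\ge0$, let $R_v(\alpha,n)$ be the span of the formal even monomials
$$s_v^{\,2^{v-1}\alpha+i}(\log s_v)^e\qquad(i\in\mathbb Z,\ i\le n,\ 0\le e\le n),$$
modulo those with $i\le n-b_v$. Let $x_v$ act as $d/ds_v$, so that $x_v^{b_v}=0$. There are evident equivariant maps
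$$R_v(\alpha,n)\to R_v(\alpha,n+1),\qquad R_v(\alpha,n)\otimes R_v(\alpha',n')\to R_v(\alpha+\alpha',n+n'),$$
the second defined when $\alpha+\alpha'<1$.

Put $\nu=\nu_v(\alpha)=\lfloor2^v\alpha\rfloor^2$, and define
$$S_{v,\alpha}=R_v(\alpha,\nu),\qquad P_{v,\alpha}=\begin{cases}R_v(\alpha,\nu-1)&v\ge|\alpha|,\\ R_v(\alpha,\nu)&v<|\alpha|.\end{cases}$$
Let $\varepsilon:P_{v,\alpha}\to S_{v,\alpha}$ be the natural map. Since $\nu<4^v$, we have $\dim S_{v,\alpha}\le2^{4v+1}$. For $v>|\alpha|$ the exponents are integers, and the constant $1$ is a nonzero element of both modules.

For a $k[x_v]$-module $V$, write $\Gamma_v(V)=\Lambda(\xi_v)\otimes V$, with differential $\xi_vx_v$.

**Lemma 6.1.** *The image of $H\Gamma_v(P_{v,\alpha})\to H\Gamma_v(S_{v,\alpha})$ is zero if $v=|\alpha|$, and is $k\cdot1$ if $v>|\alpha|$.*

*Proof.* A monomial with $i,e\le\nu-1$ has an antiderivative with $i,e\le\nu$. So $\varepsilon$ induces zero on cokernels of $x_v$.

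Now let $f\in P_{v,\alpha}$ be killed by $x_v$, and decompose it according to $i$. The component with $i=\nu-b_v$ dies in $S_{v,\alpha}$. Every other component has derivative zero before passing to the quotient, so it is constant. When $v=|\alpha|$ the exponents lie in $\frac12+\mathbb Z$, so there are no constants. ∎

Let $S_\alpha=\bigotimes_vS_{v,\alpha}$ and $P_\alpha=\bigotimes_vP_{v,\alpha}$, where almost all factors of a pure tensor are required to equal $1$. Put $S=\bigoplus S_\alpha$ and $P=\bigoplus P_\alpha$. These are $\mathfrak a$-modules, and we have a map $\varepsilon:P\to S$.

We have $\nu_v(\alpha)+\nu_v(\alpha')\le\nu_v(\alpha+\alpha')$. The inequality is strict when $2^v(\alpha+\alpha')\in\mathbb Z$. In that case either $2^v\alpha$ and $2^v\alpha'$ are both positive integers, or their floors sum to $2^v(\alpha+\alpha')-1$.

Multiplication of monomials therefore defines an $\mathfrak a$-equivariant map
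$$\mu:S\otimes S\to P,$$
which we take to be zero on $S_\alpha\otimes S_{\alpha'}$ if $\alpha+\alpha'\ge1$. Both $\mu(f,g)$ and $\mu(\varepsilon\mu(f,g),h)$ are symmetric in their arguments. Thus $\varepsilon\mu$ and $\mu(\varepsilon\otimes\varepsilon)$ make $S$ and $P$ nonunital commutative algebras, with $\mathfrak a$ acting by derivations. The map $\varepsilon$ is multiplicative.

Put
$$\tau_j=\prod_{v\le j}s_v^{\,2^{v-1-j}}\in P_{2^{-j}}.$$
Then $\tau_{j+1}^2$ is the monomial $\tau_js_{j+1}$. Monomials with $i=e=0$ are never truncated, since $\nu<b_v$. Consequently
$$\tau_j=x_{j+1}(\tau_{j+1}^2),\qquad \varepsilon(\tau_j)^m\ne0\quad\text{for }1\le m<2^j.\tag{6.2}$$

## 7. The algebra $A$

Let $\Gamma(S)=\Lambda\otimes S$ with differential $\sum_v\xi_vx_v$, and define $\Gamma(P)$ likewise. They are nonunital cdgas over $\Lambda$, and hence over $B$.

**Proposition 7.1.** *The map $\varepsilon$ factors as strict maps of dg $B$-modules*
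$$\Gamma(P)\xrightarrow{\ \iota\ }N\xrightarrow{\ \pi\ }\Gamma(S),$$
*with $\dim H(N)=2n_1$ and $H(\pi)=0$.*

*Proof.* We first map $\Gamma(S)$ to modules that detect its cohomology. We then cancel the excess cohomology of those modules, as in Proposition 4.2.

**Step 1: detecting the cohomology of $\Gamma(S)$.** Write $H_{v,\alpha}=H\Gamma_v(S_{v,\alpha})$. For $v>|\alpha|$, let $t_v:\Gamma_v(S_{v,\alpha})\to k$ set $\xi_v=0$ and take the coefficient of $1$. Let $\bar H_{v,\alpha}$ be the kernel of $t_v$ on cohomology. For $v=|\alpha|$, put $\bar H_{v,\alpha}=H_{v,\alpha}$. The Künneth formula gives
$$H\Gamma(S_\alpha)=\bigoplus_{j\ge|\alpha|}\Big(\bigotimes_{v<j}H_{v,\alpha}\Big)\otimes\bar H_{j,\alpha}\otimes1\otimes1\otimes\cdots.\tag{7.1}$$

Fix $j\ge|\alpha|$. Let $C$ be the cone of $\Gamma_j(P_{j,\alpha}/k)\to\Gamma_j(S_{j,\alpha}/k)$, omitting the quotients if $j=|\alpha|$. It is quasi-isomorphic to the cone of $\Gamma_j(\varepsilon)$. By Lemma 6.1, $\bar H_{j,\alpha}$ injects into $H(C)$. Choose a $k$-linear chain map $C\to\bar H_{j,\alpha}$ inducing a retraction.

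Since $\Lambda(\xi_j)$ is self-dual, this chain map is the $\xi_j$-coefficient of a $\Lambda(\xi_j)$-linear chain map $C\to\bar H_{j,\alpha}[1]\otimes\Lambda(\xi_j)$. Equivalently, we have a $\Lambda(\xi_j)$-linear chain map
$$\sigma_{j,\alpha}:\Gamma_j(S_{j,\alpha})\to\bar H_{j,\alpha}[1]\otimes\Lambda(\xi_j)$$
and a $\Lambda(\xi_j)$-linear nullhomotopy of $\sigma_{j,\alpha}\varepsilon$. Both vanish on $1$ when $j>|\alpha|$.

Define the $\Lambda_{j-1}$-module
$$U'_j=\bigoplus_{|\alpha|\le j}\Big(\bigotimes_{v<j}\Gamma_v(S_{v,\alpha})\Big)\otimes\bar H_{j,\alpha}[1].$$
The maps $\mathrm{id}\otimes\sigma_{j,\alpha}\otimes t_{j+1}\otimes t_{j+2}\otimes\cdots$ assemble to a $\Lambda$-linear chain map
$$\sigma:\Gamma(S)\to\bigoplus_jU'_j\otimes\Lambda(\xi_j).$$
The nullhomotopies assemble to a $\Lambda$-linear nullhomotopy of $\sigma\varepsilon$. Both land in the direct sum, because of the vanishing on $1$. By (7.1), taking the $\xi_j$-coefficient in the $j$th summand turns $H(\sigma)$ into an isomorphism
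$$H\Gamma(S)\cong\bigoplus_jH(U'_j)\,\xi_j.\tag{7.2}$$

**Step 2: the cancelling modules.** Put
$$E_j=\bigoplus_{e=1}^{b_j}k[x_j]/(x_j^e),\qquad \mathbf E_j=\bigotimes_{v<j}\Gamma_v(E_v),\qquad U_j=\mathbf E_j^{\,n_j|n_j}.$$
Let $\Omega_j=C_*(kx_j;\Delta)^\vee$. The map $\Delta\to k$ induces an injective quasi-isomorphism $\Lambda(\xi_j)\to\Omega_j$. Put $D_j=U_j\otimes\Omega_j$. This is a $\Lambda_j$-module, and
$$H(D_j)=H(U_j)\oplus H(U_j)\xi_j.$$

Let $\mathfrak f_j$ act trivially on $E_j$, and put
$$K_j=\mathbf E_j\otimes C_*(\mathfrak b_j;M_j\otimes E_j^\vee)^\vee.$$
It is a $B$-module through $B\to Y_j\to C^*(\mathfrak a_{j-1}\times\mathfrak b_j)$. We construct maps $K_j\to D_{j+1}$ and $K_j\to D_j$.

Lemma 3.1 gives a map
$$\Delta^{n_{j+1}|n_{j+1}}\otimes E_j^\vee\to M_j\otimes E_j^\vee$$
of modules over $kx_j\times kx_{j+1}$. On the source, $x_{j+1}$ acts on $\Delta$ and $x_j$ acts on $E_j^\vee$. On the target, $x_{j+1}$ acts as $c_j$. Taking chains, dualizing and tensoring with $\mathbf E_j$ gives $K_j\to D_{j+1}$.

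For the second map, consider $J\otimes E_j^\vee$ for each copy of $M$ in $M_j$. Let $x$ denote the diagonal action of $x_j$. Since $x_j^{b_j}E_j=0$, the operator
$$x_j^{b_j}\otimes1=(x-1\otimes x_j)^{b_j}$$
is $x$ times an operator commuting with $x$. By the Clebsch–Gordan rule, $J\otimes E_j^\vee$ has $4\dim E_j$ blocks, all of length greater than $a_j$. It is therefore good, by (3.2).

Over all copies of $M$, the number of blocks is
$$n''_j=8\dim(E_j)\,n_{j+1}/a_j\le a_j,$$
by (6.1). Put $U''_j=\mathbf E_j^{\,n''_j|n''_j}$, viewed as a summand of $U_j$. Lemma 2.2 gives a map $K_j\to U''_j\otimes\Omega_j\subset D_j$.

Both maps are $B$-linear, by (4.3). We compute them on cohomology using (2.1). The module $M_j/\mathfrak f_jM_j$ is the direct sum of the span of the $\beta$'s and the copies of $J$, and the elements $w_\sigma$ vanish in it. Together with Lemma 2.2, this shows that $K_j\to D_{j+1}\oplus D_j$ induces an isomorphism
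$$H(K_j)\cong H(U_{j+1})\oplus H(U''_j)\xi_j\ \subset\ H(D_{j+1})\oplus H(D_j).\tag{7.3}$$

**Step 3: assembly.** By the Jordan decomposition, $S_{v,\alpha}$ is a summand of a sum of $2^{4v+1}$ copies of $E_v$. Each parity of $\bar H_{j,\alpha}$ has dimension at most $2^{4j+1}$. There are fewer than $2^j$ values of $\alpha$ with $|\alpha|\le j$. Since
$$2^j\prod_{v\le j}2^{4v+1}=2^{2j^2+4j}\le a_j,$$
the module $U'_j$ is a summand of $\mathbf E_j^{\,a_j|a_j}$. We can therefore choose a decomposition of dg $\Lambda_{j-1}$-modules
$$U_j=U'_j\oplus U''_j\oplus U'''_j.$$
Put $\bar D_j=D_j/(U'''_j\otimes\xi_j)$. Then
$$H(\bar D_j)=H(U_j)\oplus H(U'_j)\xi_j\oplus H(U''_j)\xi_j.$$

Steps 1 and 2 give a $B$-linear chain map
$$\Phi:\Gamma(S)\oplus\bigoplus_{j\ge1}K_j\to\bigoplus_{j\ge1}\bar D_j.$$
By (7.3), $\bigoplus H(K_j)$ maps isomorphically onto the sum of the $H(U_j)$ for $j\ge2$ and all the $H(U''_j)\xi_j$. By (7.2), $H\Gamma(S)$ maps isomorphically onto $\bigoplus H(U'_j)\xi_j$ modulo $\bigoplus H(U_j)$. Hence $H(\Phi)$ is injective, with cokernel $H(U_1)=k^{n_1|n_1}$.

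Let $N=\mathrm{cone}(\Phi)[-1]$, and let $\pi$ be its projection to $\Gamma(S)$. Then $\dim H(N)=2n_1$ and $H(\pi)=0$. The map $(\varepsilon,0)$ and the nullhomotopy of $\sigma\varepsilon$ define $\iota$, with $\pi\iota=\varepsilon$. ∎

Extend $\mu$ to a $\Lambda$-bilinear chain map $\Gamma(S)\otimes\Gamma(S)\to\Gamma(P)$. Define a product on $N$ by
$$n\cdot n'=\iota\,\mu(\pi n,\pi n').$$
It is $B$-bilinear and graded commutative, and it satisfies the Leibniz rule. It is associative because
$$(nn')n''=\iota\,\mu\big(\varepsilon\mu(\pi n,\pi n'),\pi n''\big)$$
is graded symmetric. Both $\iota$ and $\pi$ are multiplicative.

**Definition.** Let $A=B\oplus N$, with this product on the ideal $N$.

Then $\dim H(A)=2+4n_1$. Since $H(\pi)=0$, the ideal $H(N)$ has square zero, so the augmentation ideal of $H(A)$ is nilpotent. Proposition 5.2 gives (b) and (c) for $A$.

## 8. The smashing localization

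Let $\mathfrak a$ act on $\mathcal O_j$ by right translation through $\mathfrak a_j$. Form the coinduced nonunital algebras
$$\mathcal P_j=(\mathcal O_j\otimes P)^{\mathfrak a}.$$
The group $G_j$ acts on $\mathcal P_j$ by left translation, and $\mathcal P_j\subset\mathcal P_{j+1}$. Evaluation at the identity is an $\mathfrak a$-equivariant algebra map $\mathrm{ev}:\mathcal P_j\to P$.

Let $L_j\subset P$ be the $\mathfrak a$-submodule generated by $\tau_j$. It is finite-dimensional and is killed by $x_v$ for $v>j$. By (6.2), $L_j\subset L_{j+1}^2$.

For any $\mathfrak a$-submodule $L\subset P$ killed by all $x_v$ with $v>j$, restriction to $Z_j$ identifies $(\mathcal O_j\otimes L)^{\mathfrak a}$ with $\mathcal O(Z_j)\otimes L$, by (5.1). This identification respects products. Hence
$$(\mathcal O_j\otimes L_j)^{\mathfrak a}\subset\big((\mathcal O_{j+1}\otimes L_{j+1})^{\mathfrak a}\big)^2.$$
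We can thus inductively choose finite-dimensional $G_j$-subrepresentations $V_j\subset(\mathcal O_j\otimes L_j)^{\mathfrak a}$ with
$$\tau_j\in\mathrm{ev}(V_j),\qquad V_j\subset V_{j+1}^2.$$

For a finite-dimensional subrepresentation $V\subset\mathcal P_j$, the composite $C^*(\mathfrak g_j;V)\to\Gamma(P)\xrightarrow{\iota}A$ is $C^*(\mathfrak g_j)$-linear. It extends to a map of $A$-modules
$$f_V:\underline V\to A,\qquad 1\otimes v\mapsto\iota(\mathrm{ev}\,v).$$
This map is unchanged on increasing $j$. Since $\iota\circ\mathrm{ev}$ is multiplicative, $f_V\otimes f_{V'}$ is the composite of $f_{VV'}$ with the map induced by $V\otimes V'\to VV'$. Put $f_j=f_{V_j}$.

**Lemma 8.1.**

1. *Each $f_j$ kills $k$.*
2. *$f_j^{\otimes m}\neq0$ for $1\le m<2^j$.*
3. *If $f_{2j}^{\otimes2^j}$ kills an $A$-module $M$, then so does $f_j^{\otimes(4j+6)}$.*

*Proof.* (1) The map $f_j$ lands in $N$, on which the augmentation vanishes.

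(2) Base change along the cdga map $A\to\Lambda\oplus\Gamma(S)\to k\oplus S$ given by $(\varphi,\pi)$ and then by setting all $\xi_v=0$. The target has zero differential. The module $\underline{V_j}$ becomes the free module on $V_j$. The image of $f_j^{\otimes m}$ then contains $\varepsilon(\tau_j)^m$, which is nonzero by (6.2).

(3) Put $\tilde A=A\otimes_{C^*(\mathfrak g_{2j})}k$, and let $F$ be the fibre of $A\to\tilde A$. Let $I$ be the augmentation ideal of $C^*(\mathfrak g_{2j})$. By Proposition 5.1(2) and Lemma 2.1, the map $I^{\otimes(4j+6)}\to B$ is null. Hence $F^{\otimes(4j+6)}\to A$ is null.

Let $V'=(V_{2j})^{2^j}\subset\mathcal P_{2j}$. It contains $V_j$. The surjection $V_{2j}^{\otimes2^j}\to V'$ splits as a map of vector spaces. So the induced map of $A$-modules splits after tensoring with $\tilde A$. Therefore $f_j\otimes\tilde A$ factors through $f_{2j}^{\otimes2^j}\otimes\tilde A$.

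By hypothesis, it follows that $f_j\otimes\tilde A\otimes M=0$. So $f_j\otimes M$ factors through $F\otimes M\to M$. By induction on $d$, the map $f_j^{\otimes d}\otimes M$ factors through $F^{\otimes d}\otimes M\to M$. Take $d=4j+6$. ∎

*Proof of Theorem A(a).* Define a full subcategory of $\mathrm{Mod}(A)$ by
$$\mathcal D=\{M:\ f_j^{\otimes(4j+6)}\text{ kills }M\text{ for all }j\ge7\}.$$
It is closed under shifts and direct sums. It is closed under products because each $\underline{V_j}$ is dualizable.

It is also closed under extensions. Let $M$ be an extension of two objects of $\mathcal D$, and let $j\ge7$. By Lemma 2.1, $f_{2j}^{\otimes(16j+12)}$ kills $M$. Since $16j+12\le2^j$, Lemma 8.1(3) shows that $f_j^{\otimes(4j+6)}$ kills $M$.

Thus $\mathcal D$ is a stable subcategory closed under all limits and colimits. The reflection theorem [RS, Theorem 6.2] says that a full subcategory of a presentable $\infty$-category closed under limits and filtered colimits is presentable. So the inclusion of $\mathcal D$ has a left adjoint.

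The resulting localization $L$ of $\mathrm{Mod}(A)$ preserves colimits, so it is smashing. Its kernel is automatically a tensor ideal, since $A$ generates $\mathrm{Mod}(A)$. By Lemma 8.1(1) and (2), we have $k\in\mathcal D$ and $A\notin\mathcal D$. So $L$ is neither zero nor the identity.

By Mathew's theorem [Ma, Theorem 1.4], thick subcategories of perfect modules over a noetherian rational $\mathbb E_\infty$-ring correspond to specialization-closed sets of homogeneous primes of its even homotopy ring. Our ring has only one such prime. Its only finite localizations are therefore zero and the identity. Hence $L$ is not finite. ∎

## 9. Proof of Corollary B

Take $k=\mathbb Q$, and let $H$ be the cohomology of the augmentation ideal of $A$. Homotopy transfer gives a minimal $\mathbb Z/2$-graded $C_\infty$-structure $(m_n)_{n\ge2}$ on $H$. Its bar-cobar rectification, with a unit adjoined, is equivalent to $A$ [LV, §§10.3, 11.4].

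Place the odd part of $H$ in cohomological degree $3$ and the even part in degree $4$. Let $u$ have degree $2$. In a $\mathbb Z$-graded structure, $m_n$ has degree $2-n$, so its values on $H^{\otimes n}$ must lie in degrees at least $2n+2>4$. There is therefore a unique way to insert positive powers of $u$ that makes the $m_n$ homogeneous. This defines a $\mathbb Q[u]$-linear $C_\infty$-structure on $H[u]$. The identities hold because they hold after inverting $u$.

Rectify over $\mathbb Q[u]$ and adjoin a unit. The bar-cobar construction commutes with inverting $u$, so we obtain a $\mathbb Z$-graded cdga $R$ with
$$H^*(R)=\mathbb Q[u]\oplus H[u],\qquad R[u^{-1}]\simeq A.$$
Its cohomology is simply connected and of finite type. By Sullivan's realization theorem [FHT, §17], $R\simeq C^*(Y;\mathbb Q)$ for a simply connected space $Y$.

The category $\mathrm{Mod}(A)$ is the full tensor ideal of $\mathrm{Mod}(R)$ on which $u$ acts invertibly. So the square-zero module and the distinct Bousfield classes persist over $R$.

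The functor $M\mapsto L(M[u^{-1}])$ is a smashing localization of $\mathrm{Mod}(R)$. Since $L$ annihilates no nonzero perfect $A$-module, this functor annihilates the same compact objects as $M\mapsto M[u^{-1}]$. Its kernel is strictly larger, so it is not finite.

For the connective example, place $H$ in cohomological degrees $-2$ and $-3$, and $u$ in degree $-2$. The values of $m_n$ must then lie in degrees at most $2-3n\le-4$, and the same argument applies. ∎
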